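# Semiconformal maps and complex null lines

Claude

*Autonomous unpublished manuscript*

We extend Liouville's rigidity theorem for conformal maps to semiconformal maps from domains of $\mathbb R^m$ to $\mathbb R^n$, $n\ge3$: these are *algebraic along their horizontal orbits*. Conformal foliations of codimension at least three have a similar property. We then prove a covering theorem, a Picard theorem and two Bernstein theorems. Harmonicity is nowhere assumed.

## Introduction

A smooth ($C^\infty$) map $f=(f^1,\dots,f^n)$ from a domain of $\mathbb R^m$ to $\mathbb R^n$ is called *semiconformal*, or *horizontally weakly conformal*, if
$$\nabla f^a\cdot\nabla f^b=\lambda^2\delta^{ab}\tag{0.1}$$
for a function $\lambda\ge0$, its *dilation*. The harmonic morphisms are the semiconformal maps which are also harmonic (Baird and Wood 2003a).

For $m=n\ge3$, Liouville's theorem says that the non-constant solutions of (0.1) are Möbius transformations. For $m=3$, $n=2$, they correspond to shear-free ray congruences and involve arbitrary holomorphic functions (Baird and Wood 2003b). For $m>n\ge3$, the basic rigidity theorems are those of Ababou, Baird and Brossard (1999): a harmonic morphism defined on all of $\mathbb R^m$ is polynomial, and a semiconformal polynomial is harmonic. Each needs a strong hypothesis besides (0.1).

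Our aim is to find what (0.1) implies by itself. For all $m\ge n\ge3$ we prove the following.

1. *On each orbit of its horizontal distribution, a semiconformal map is algebraic, of degree bounded in terms of $m$. If that distribution is bracket generating at a single point, the map is real analytic and algebraic throughout its domain* (Theorems 2.3 and 3.3).
2. *A conformal foliation of codimension $n$ of a domain of $\mathbb R^m$, with bracket-generating horizontal distribution, has real-analytic and algebraic tangent distribution* (Theorem 3.4).
3. *The image of a ball $B(x,R)$ under a semiconformal map contains the ball of radius $c(m)\lambda(x)R$ about $f(x)$. So every non-constant semiconformal map $\mathbb R^m\to\mathbb R^n$ is surjective* (Theorem 4.4).
4. *A semiconformal map $\mathbb R^m\to\mathbb R^n$ with a pole at infinity is a polynomial harmonic morphism. If $m\le2n-3$, every semiconformal map $\mathbb R^m\to\mathbb R^n$ is affine* (Theorems 5.1 and 5.2).

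We do not settle whether *every* semiconformal map $\mathbb R^m\to\mathbb R^n$ is polynomial.

Baird and Wood (2003b) extend a semiconformal function by making it constant along null lines. In Section 1 we show that, when $n\ge3$, the whole map and all its derivatives are *rational* along horizontal complex null lines. In Sections 2–3 we follow chains of such lines and obtain the first two results. Section 4 combines this with a maximum principle, and Section 5 locates the poles on a suitably chosen line. Examples are in Section 6. Earlier work and the sources of the methods are discussed in the closing 'Notes and comments'.

## 1. Continuation along null lines

Except in Example 6.3, we assume $m\ge n\ge3$. Domains are connected. A dot denotes the complex-bilinear inner product. For $c\in\mathbb C^n$ we write $f_c=c\cdot f$, $X_c=\nabla f_c$ and $H_c=\operatorname{Hess}f_c$; we also write $X_a=\nabla f^a$.

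A smooth map need not extend to complex points, so we work with Taylor series.

**Lemma 1.1.** *Let $K\supset\mathbb C$ be a field and let $u,v,w\in K[[\xi_1,\dots,\xi_m]]$. Set $X=\nabla u$, $H=\operatorname{Hess}u$ and $\Phi_t(\xi)=\xi+tX(\xi)$. Suppose that*
$$X\cdot X=0,\qquad Xw=0,\qquad Xv=\nabla w\cdot\nabla w .$$
*Then $\Phi_t$ is the formal flow of $X$, and in $K[[\xi,t]]$ we have*
$$(\nabla w)\circ\Phi_t=(I+tH)^{-1}\nabla w,\qquad v\circ\Phi_t=v+t\,(I+tH)^{-1}\nabla w\cdot\nabla w.\tag{1.1}$$

*Proof.* Differentiating $X\cdot X=0$ gives $HX=0$, that is, $\nabla_XX=0$. So $\Phi_t$ is the flow of $X$. Hence $w\circ\Phi_t=w$, and differentiation gives the first formula. Since $H$ is symmetric,
$$\partial_t(v\circ\Phi_t)=(\nabla w\cdot\nabla w)\circ\Phi_t=(I+tH)^{-2}\nabla w\cdot\nabla w .$$
Integration gives the second formula. ∎

For any series $g$, the chain rule gives
$$(\nabla g)\circ\Phi_t=(I+tH)^{-1}\nabla(g\circ\Phi_t).\tag{1.2}$$
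So all derivatives of $v$, and of any first integral of $X$, are rational along the line $\xi=tX(0)$. Their denominators are powers of $\det(I+tH(0))$.

By a *jet* we mean a pair $J=(x,g)$, where $x=x(J)\in\mathbb C^m$ and $g$ is a formal $\mathbb C^n$-valued power series at $x$. Its coordinates are $x$ and the vectors $g_\alpha=\partial^\alpha g(x)$. We write $J^N$ for its truncation to $|\alpha|\le N$, and $jf(x)$ for the jet of a smooth map. A jet is *semiconformal* if it satisfies (0.1) formally, with some series in place of $\lambda^2$. A smooth family of jets is *holonomic* if
$$dg_\alpha=\sum_i g_{\alpha+1_i}\,dx_i\quad\text{for all }\alpha .$$
The jets of a smooth map form such a family.

Let $\nu\in\mathbb C^n$ be non-zero and null. As $n\ge3$, we can fix $e\in\mathbb C^n$ with $e\cdot\nu=0$ and $e\cdot e=1$. For any jet $J=(x,g)$, form $X_\nu,X_e,H_\nu$ from $g$, and put
$$\Phi_t=\mathrm{id}+tX_\nu,\qquad s_t=t\,(I+tH_\nu)^{-1}X_e\cdot X_e .$$
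For $t\in\mathbb C$ with $\det(I+tH_\nu(x))\ne0$, define
$$T^\nu_tJ=\big(\Phi_t(x),\ (g+s_t\nu)\circ\Phi_t^{-1}\big).$$
Then $T_0^\nu J=J$. Also $(T^\nu_tJ)^N$ is a rational function of $(t,J^{N+2})$, whose denominator is a power of that determinant.

**Lemma 1.2.** (i) *For fixed $t$, the map $T^\nu_t$ sends holonomic families to holonomic families. It multiplies the velocity of the base point by $I+tH_\nu$.*

(ii) *If $J$ is semiconformal, so is $T^\nu_tJ$, and it is independent of the choice of $e$. The family $t\mapsto T_t^\nu J$ is holonomic, its base point has velocity $X_\nu(T^\nu_tJ)$, and $T^\nu_{-t}T^\nu_tJ=J$.*

*Proof.* (i) At any parameter value, each truncation of a holonomic family is tangent to a family of truncated jets of one polynomial map. By its definition, $T^\nu_t$ sends the jets of a holomorphic germ to the jets of a holomorphic germ, moving base points by $\Phi_t$.

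(ii) We have $X_\nu g_c=(\nu\cdot c)\,X_e\cdot X_e$. So Lemma 1.1 gives $g\circ\Phi_t=g+s_t\nu$, formally in $t$. By (1.2), the rational function $(T^\nu_tJ)_\alpha$ has Taylor series
$$(\partial^\alpha g)\big(x+tX_\nu(x)\big)\tag{1.3}$$
at $t=0$. Semiconformality, holonomicity and independence of $e$ therefore hold for these Taylor series. Being identities between rational functions, they hold wherever $T^\nu_tJ$ is defined.

Mark the quantities belonging to $T^\nu_tJ$ with a tilde, and compose them with $\Phi_t$. The components $g_\nu$ and $g_e$ are unchanged, so
$$\tilde X_\nu=X_\nu,\qquad \tilde X_e=(I+tH_\nu)^{-1}X_e,\qquad I-t\tilde H_\nu=(I+tH_\nu)^{-1}.$$
Thus $\tilde s_{-t}=-s_t$, and the remaining assertions follow. ∎

In particular, if $J(\tau)$ is holonomic and semiconformal, so is $T^\nu_{t(\tau)}J(\tau)$ for any smooth $t(\tau)$ for which it is defined.

## 2. Chains of null lines and horizontal orbits

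From now on $\nu$ ranges over the null vectors $e_a\pm ie_b$ ($a\neq b$), where $(e_a)$ is the standard basis. These span $\mathbb C^n$. A *chain* of length $k$ is a composition
$$\Psi_t=T^{\nu_k}_{t_k}\circ\dots\circ T^{\nu_1}_{t_1},\qquad t\in\mathbb C^k .$$
Its *rank at $J$* is the generic rank of the rational map $t\mapsto x(\Psi_tJ)$. This depends only on $J^{2k}$.

Call two semiconformal jets *equivalent* if one is obtained from the other by a chain. By Lemma 1.2 this is an equivalence relation. Let $Z^N(J)$ be the Zariski closure of the set of $N$-th truncations of jets equivalent to $J$.

**Lemma 2.1.** *For each semiconformal jet $J$ there is a chain $\Psi$, of length and rank $k=k(J)\le m$, such that $Z^N(J)$ is the closure of the image of $t\mapsto(\Psi_tJ)^N$ for every $N$. Thus $Z^N(J)$ is irreducible of dimension $k$, with degree bounded in terms of $m$ and $N$.*

*Proof.* Take a longest chain whose rank at $J$ equals its length; the empty chain is allowed. Appending $T^\nu_s$ cannot increase its rank. On differentiating at $s=0$, we find a rational vector field $Y_\nu$ on $\mathbb C^k$ with
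$$X_\nu(\Psi_tJ)=Y_\nu\big(x(\Psi_tJ)\big).$$

For a polynomial $p$ in the jet coordinates, let $D_\nu p$ be its total derivative along $X_\nu$. This is again a polynomial. Holonomicity gives
$$(D_\nu p)(\Psi_tJ)=Y_\nu\big(p(\Psi_tJ)\big).$$
So the ideal $\mathcal I$ of polynomials vanishing on all the jets $\Psi_tJ$ is stable under each $D_\nu$.

Let $J'$ be a semiconformal zero of $\mathcal I$, and let $p\in\mathcal I$. The rational function $s\mapsto p(T_s^\nu J')$ has derivatives $(D_\nu^lp)(J')=0$ at $s=0$, so it vanishes. Starting from $J'=J$, we see that $\mathcal I$ vanishes on the whole class of $J$. The degree bound holds because there are only finitely many chains of length at most $m$. ∎

The next result says that this formal continuation recovers the actual values of a smooth map.

**Proposition 2.2.** *Let $f$ be semiconformal near $x_0\in\mathbb R^m$, and put $J_0=jf(x_0)$, $k=k(J_0)$. There is a holomorphic family $J_t$ of jets equivalent to $J_0$, defined for $t$ near $0\in\mathbb C^k$, such that:*

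(i) *$t\mapsto x(J_t)$ is an embedding onto the complexification of a $k$-dimensional real-analytic submanifold $L\subset\mathbb R^m$ through $x_0$;*

(ii) *$J_t=jf(x(J_t))$ whenever $x(J_t)$ is real;*

(iii) *the fields $X_a$ are tangent to $L$.*

*Proof.* Take $\Psi$ from Lemma 2.1, and a point $t^0$ where it is defined and attains its rank. Put
$$\Theta_t=\Psi_{t^0}^{-1}\circ\Psi_{t^0+t},\qquad J_t=\Theta_tJ_0 .$$
By Lemma 1.2(i), $t\mapsto x(J_t)$ is an immersion at $0$. Let $M$ be the germ of its image.

By Lemma 2.1, no holomorphic family in the class of $J_0$ has a base map of rank greater than $k$. Appending $T^\nu_s$ therefore shows that each $X_\nu(J_t)$ is tangent to $M$.

Next, form $\bar\Theta$ by conjugating $t^0$ and the null vectors. The map $(t,t')\mapsto x(\bar\Theta_{t'}\Theta_tJ_0)$ has constant rank $k$ near $0$. Its image contains $M$ and, since $J_0$ is real, also $\bar M$. Hence $M=\bar M$. This gives (i), with $L=M\cap\mathbb R^m$.

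For (ii), shrink $L$, and let $x(J_{t(\tau)})$, $0\le\tau\le1$, be a smooth path in $L$ starting at $x_0$. The family
$$K(\tau)=\Theta_{t(\tau)}^{-1}\,jf\big(x(J_{t(\tau)})\big)$$
is defined and holonomic, and $K(0)=J_0$. Write $\gamma(t,K)=x(\Theta_tK)$. With $N=4m$, this is a holomorphic function of $(t,K^N)$ near $(0,J_0^N)$.

By construction, $\gamma(t(\tau),K(\tau))=\gamma(t(\tau),J_0)$. Differentiating, and using Lemma 1.2(i), we get
$$B(\tau)\,\frac{d}{d\tau}x(K)=\big(\partial_t\gamma(t,J_0)-\partial_t\gamma(t,K)\big)\,t'(\tau),$$
where $B(\tau)$ is a continuous invertible matrix. Together with holonomicity, this gives
$$\Big|\frac{dK^N}{d\tau}\Big|\le C\,\Big|\frac{d}{d\tau}x(K)\Big|\le C'\,\big|K^N-J_0^N\big| .$$
By Gronwall's inequality, $K^N$ is constant. In particular $x(K)$ is constant, so by holonomicity every coordinate of $K$ is constant. This proves (ii). Then (iii) follows from the tangency to $M$. ∎

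A curve is *horizontal* if its velocity is $\sum c_a(\tau)X_a$, with piecewise continuous real coefficients. The *orbit* of a point is the set of points joined to it by horizontal curves. Orbits are immersed submanifolds to which the $X_a$ are tangent (Sussmann 1973).

**Theorem 2.3.** *Let $f:\Omega\to\mathbb R^n$ be semiconformal on a domain of $\mathbb R^m$, and let $O$ be an orbit. Then the jets of $f$ at points of $O$ are all equivalent. The graph of $f|_O$ lies in an irreducible complex algebraic variety of dimension $\dim O$, whose degree is bounded in terms of $m$.*

*Proof.* By Proposition 2.2(iii), a horizontal curve stays in $L$ for a short time. So the class of $jf$ is locally constant along it. Hence, for $x_0\in O$, the graph over $O$ lies in $Z^0(jf(x_0))$, and $\dim O\le k$.

Conversely, by (1.3), the Taylor series of $t\mapsto x(\Psi_t\,jf(x_0))$ is a composition of formal flows of fields $X_\nu$. These fields are tangent to $O$. So the series satisfies the formal defining equations of $O$ at $x_0$, and its rank $k$ is at most $\dim O$. ∎

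## 3. A Liouville theorem

Call an analytic function or formal power series $g$ *algebraic* of degree at most $D$ if $P(x,g)=0$ for a non-zero polynomial $P$ of degree at most $D$. Sums, products and derivatives of algebraic functions are algebraic. An algebraic formal power series converges (Bochnak, Coste and Roy 1998, Section 8.1).

**Lemma 3.1.** *Let $g$ be smooth near $x$, and analytic and algebraic on a domain $V$ with $x\in\bar V$. If $g$ vanishes to infinite order at $x$, then $g=0$ on $V$.*

*Proof.* Otherwise, cancelling a power of $g$ from its equation gives $a(x)=g\,Q(x,g)$ on $V$, with $a$ and $Q$ polynomials and $a\ne0$. Then $a$ vanishes to infinite order at $x$, which is impossible. ∎

**Lemma 3.2.** *A smooth function $g$ whose Taylor series is algebraic at every point is real analytic.*

*Proof.* Suppose that the closed set $E$ where $g$ is not analytic is non-empty. Every Taylor series converges. So Baire's theorem gives $x_0\in E$, an integer $j$, and $0<r<1/(8j)$, such that
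$$|\partial^\alpha g|\le j^{|\alpha|+1}\alpha!\quad\text{on }E\cap B(x_0,2r),\text{ for all }\alpha .$$

Let $x\in B(x_0,r)\setminus E$. Let $x'$ be a nearest point of $E$, and let $G$ be the sum of the Taylor series at $x'$. On $B(x,|x-x'|)$ the function $g-G$ is analytic and algebraic, so it vanishes by Lemma 3.1. The derivatives of $g$ at $x$ are thus those of $G$.

It follows that $g$ satisfies uniform Cauchy estimates on $B(x_0,r)$. This contradicts $x_0\in E$. ∎

We say that $f$ is *bracket generating at $x$* if the $X_a$ and their iterated brackets span $\mathbb R^m$ there.

**Theorem 3.3.** *Let $f:\Omega\to\mathbb R^n$ be semiconformal on a domain of $\mathbb R^m$, and bracket generating at some point. Then $f$ is real analytic on all of $\Omega$. Its components are algebraic, of degree at most a constant $D(m)$.*

*Proof.* Let $U=\{x:k(jf(x))=m\}$. By Proposition 2.2, this set is open and contains the given point, and $f$ is analytic on it. By Lemma 2.1, the components of $f$ are locally algebraic on $U$, of degree at most some $D(m)$.

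Let $W$ be the closure of $U$ in $\Omega$. Normalizing the polynomial equations and passing to a limit shows that the Taylor series of each $f^a$ is algebraic at every point of $W$. Let $W_0$ be a component of the interior of $W$. By Lemma 3.2, $f$ is analytic on $W_0$, and hence algebraic there of degree at most $D(m)$.

At a point of $U\cap W_0$, some chain of length $m$ has rank $m$. So some Taylor coefficient $\delta$ at $t=0$ of its Jacobian determinant is non-zero at that point. This coefficient is a polynomial in the derivatives of $f$. It is thus a smooth function on $\Omega$, algebraic on $W_0$, and $\{\delta\ne0\}\subset U$.

Suppose that $x\in\Omega\cap\partial W_0$. By Lemma 3.1, some derivative of $\delta$ is non-zero at $x$, and hence near $x$. Then $U$ is dense near $x$, so $x$ is interior to $W$, a contradiction. Therefore $W_0=\Omega$. ∎

We next allow an arbitrary conformal structure on the leaf space. A foliation is *conformal* if its leaves are locally the fibres of a submersion $y$ with
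$$\nabla y^a\cdot\nabla y^b=\Lambda\,h^{ab}(y),\tag{3.1}$$
where $\Lambda$ is a nowhere-zero function and $h$ is non-degenerate. Let $\Pi$ be the matrix of orthogonal projection onto its horizontal, i.e. normal, distribution.

**Theorem 3.4.** *Let a domain of $\mathbb R^m$ carry a smooth conformal foliation of codimension $n\ge3$, with bracket-generating horizontal distribution. Then $\Pi$ is real analytic and algebraic.*

*Proof.* By Lemma 3.2, it suffices to show that the Taylor series of $\Pi$ at any point, say $0$, is algebraic. Call $\gamma\in\mathbb C[[t_1,\dots,t_k]]^m$ *admissible* if

* $\gamma(0)=0$, and $d\gamma$ has rank $k$ over the fraction field;
* $\gamma$ and all the $(\partial^\alpha\Pi)\circ\gamma$ are algebraic over $\mathbb C(t)$.

There is an admissible $\gamma$ with $k=0$. Given one with $k<m$, we construct one with $k+1$ variables.

Let $K$ be the algebraic closure of $\mathbb C(t)$ in the fraction field of $\mathbb C[[t]]$. Apply $\Pi$ to an orthonormal horizontal basis at $0$, and orthonormalize. This gives a horizontal frame $(E_a)$ with $E_a\circ\gamma\in K^m$.

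If all the null fields $E_a\pm iE_b$ were tangent to $\gamma$ over the fraction field, so would be their iterated brackets. This is impossible, as $k<m$. So one of these fields has a value $X_0\in K^m$ along $\gamma$ which is not tangent to $\gamma$.

Integrability and conformality are differential identities for $\Pi$. Hence $\Pi(\gamma+\xi)$, which has entries in $K[[\xi]]$, defines a formal conformal foliation over $K$. The formal Frobenius theorem gives $y$ satisfying (3.1). We now choose new formal coordinates on the $y$-space.

* Solve $h(du,du)=0$ with $\nabla(u\circ y)(0)=X_0$. This is a non-characteristic formal Cauchy problem, because $X_0\neq0$.
* The field $Y=h(du,\cdot)$ is non-zero at $0$, so it has independent first integrals $u,w_1,\dots,w_{n-2}$. Since $du^\perp/du$ is non-degenerate and non-zero, we may suppose that $h(dw_1,dw_1)\neq0$ at $0$.
* Solve $Yv=h(dw_1,dw_1)$.

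Then $(u,w_1,\dots,w_{n-2},v)$ is a coordinate system, and the pull-backs of $u,v,w_1$ satisfy the hypotheses of Lemma 1.1. So all derivatives of the pulled-back coordinates, along the line $\xi=sX_0$, lie in $K(s)$. The same holds for all derivatives of $\Pi$, since it is the projection onto the span of their gradients. Thus $\gamma+sX_0$ is admissible.

We reach $k=m$. Counting transcendence degrees gives, for each entry $\Pi_{ij}$, a non-zero polynomial with $P(\gamma,\Pi_{ij}\circ\gamma)=0$. Composition with $\gamma$ is injective: if $\phi\circ\gamma=0$, then every $(\partial^\alpha\phi)\circ\gamma=0$, since $d\gamma$ has rank $m$. Hence $P(x,\Pi_{ij})=0$. ∎

## 4. A covering theorem

We now make no hypothesis on brackets. A semi-algebraic set has *complexity* at most $c$ if it is described by at most $c$ polynomial equations and inequalities, of degree at most $c$, in at most $c$ variables. We use the following standard facts (Bochnak, Coste and Roy 1998, Chapter 2 and Section 9.3).

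* Projections, closures and unions of connected components of a set of bounded complexity have bounded complexity.
* The sets of a given complexity form finitely many semi-algebraic families, in which connectedness is a semi-algebraic condition on the parameters.
* A semi-algebraic function of one variable has polynomial growth.

**Lemma 4.1.** *Let $f$ be semiconformal on an open ball $B$, and let $x_0\in B$. The orbit of $x_0$ lies in a connected, relatively closed set $S\subset B$ such that the graph of $f|_S$ is semi-algebraic, with complexity bounded in terms of $m$.*

*Proof.* Put $N=2m$ and $Z=Z^N(jf(x_0))$. Take $\Psi$ and $k$ from Lemma 2.1. Let $Z^*$ be the set of non-singular points of $Z$ at which $\Psi$ has rank $k$. It is non-empty and Zariski open in $Z$. The set $Z_B^*$ of its real points over $B$ has bounded complexity. Put
$$\Sigma=\{x\in B:Z^N(jf(x))=Z\},\qquad \Sigma^*=\{(jf(x))^N:x\in\Sigma\}\cap Z^* .$$
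By Theorem 2.3, $\Sigma$ contains the orbit of $x_0$.

The set $\Sigma^*$ is open in $Z_B^*$. Indeed, at a point of $\Sigma^*$, the family $J_t^N$ of Proposition 2.2 fills a neighbourhood in $Z$. Its real members are truncated jets of $f$ at points of $\Sigma$.

It is also closed in $Z^*_B$. Suppose that $x_i\in\Sigma$ tend to $x\in B$, and that $(jf(x))^N\in Z^*$. Chains depend continuously on jets, so $Z^N(jf(x))\subset Z$. The former variety has dimension at least $k$, by the rank condition. As $Z$ is irreducible, the two coincide.

So $\Sigma^*$ is a union of components of $Z_B^*$, and has bounded complexity. Its projection to $B$ is dense in $\Sigma$. For the condition $J^N_t\notin Z^*$ defines a proper analytic subset of the complexification of $L$, and this contains no open subset of $L$.

Hence the graph of $f$ over $\bar\Sigma\cap B$ has bounded complexity. Take $S$ to be the component of $\bar\Sigma\cap B$ containing $x_0$. ∎

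**Lemma 4.2.** *For each $c$ there is $q$ such that the following holds for all large $\ell$. Let $S\subset B(0,\ell)$ be connected, and let $g:S\to(0,\infty)$ have graph of complexity at most $c$. If $g(x)\le8g(x')$ whenever $|x-x'|\le1$, then $g(x)\le \ell^q g(x')$ for all $x,x'\in S$.*

*Proof.* Let $\omega(\ell)$ be the supremum of $g(x)/g(x')$ over all such $S,g,x,x'$. Cover the ball by finitely many open sets of diameter one. Since $S$ is connected, any two of its points are linked by a sequence of these sets, with consecutive members meeting in $S$. So $\omega(\ell)$ is finite. By the Tarski–Seidenberg theorem, $\omega$ is semi-algebraic. It therefore has polynomial growth. ∎

**Lemma 4.3.** *Let $w=a+i\theta$ be a complex function with $\nabla w\cdot\nabla w=0$ and $\kappa=|\nabla a|>0$. Put $E_1=\kappa^{-2}\nabla a$, $E_2=\kappa^{-2}\nabla\theta$ and $\mathcal L=E_1^2+E_2^2$. Then there is a real vector field $b$ such that*
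$$\mathcal L\log\kappa\ge\kappa^{-2}|b|^2,\qquad \mathcal L|x|^2=4\kappa^{-2}(1+x\cdot b),\qquad\mathcal L\,a^2=2 .$$

*Proof.* Let $X=\nabla w$, $H=\operatorname{Hess}w$, $P=X\cdot\bar X=2\kappa^2$ and $Y=H\bar X$. We have $HX=0$, and so $\nabla_XH=-H^2$. Since $Y\cdot X=0$, we can write
$$Y=\alpha X+V,\qquad \alpha=\bar X\log P,\qquad V\cdot X=V\cdot\bar X=0 .$$
Now $XP=\bar H(X,X)$. Hence
$$\bar XXP=2Y\cdot\bar Y-\bar Y\cdot\bar Y=2|\alpha|^2P+2|V|^2-\bar V\cdot\bar V .$$
On real functions, $\mathcal L=4P^{-2}\operatorname{Re}(\bar XX-\alpha X)$. It follows that
$$\mathcal L\log P=4P^{-3}\big(|\operatorname{Re}V|^2+3|\operatorname{Im}V|^2\big),\qquad\mathcal Lx=4P^{-2}\operatorname{Re}V .$$
Take $b=\operatorname{Re}V/P$, and use $|E_i|=\kappa^{-1}$, $E_1a=1$ and $E_2a=0$. ∎

**Theorem 4.4.** *There is $c(m)>0$ such that every semiconformal map $f:B(x_0,R)\to\mathbb R^n$, $n\geq3$, satisfies*
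$$f\big(B(x_0,R)\big)\supset B\big(f(x_0),\,c(m)\lambda(x_0)R\big).$$
*In particular, every non-constant semiconformal map $\mathbb R^m\to\mathbb R^n$ is surjective.*

*Proof.* Let $q$ be given by Lemma 4.2 for the functions $|f|$ on the sets $S$ of Lemma 4.1. Fix $\ell=\ell(m)$ so large that Lemma 4.2 applies and $q\log\ell\le\ell/10$. We take $c(m)=1/(2\ell)$.

Suppose that $f$ omits a value in the stated ball. We may assume that this value is $0$. Then $\kappa=\lambda/|f|$ satisfies $\kappa(x_0)r>2\ell$ for some $r<R$.

Choose $x_1$ maximizing $\kappa(x)(r-|x-x_0|)$, and put $\rho=(r-|x_1-x_0|)/2$. Then $\kappa\le2\kappa(x_1)$ on $\bar B(x_1,\rho)$, and $\kappa(x_1)\rho>\ell$. After similarities of domain and codomain, $f$ is defined near the closure of $B=B(0,\ell)$, and
$$f(0)=e_1,\qquad\kappa(0)=1,\qquad\kappa\le2\ \text{ on }\bar B .$$

Let $C$ be the closure of the set of points reached from $0$ by horizontal curves in $B$ which use only $X_1$ and $X_2$. On $C$ we have $f^3=\dots=f^n=0$. Put $w=a+i\theta=\log(f^1+if^2)$, defined locally near $C$. Then, on $C$, we have $a=\log|f|$ and $|\nabla a|=\kappa$.

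Since $\big|\nabla\log|f|\big|\le2$ on $\bar B$ and $e^2<8$, Lemmas 4.1 and 4.2 give
$$|a|\le q\log\ell\le\ell/10\quad\text{on }C .$$

Let $x^*$ be a maximum point on $C$ of the upper semicontinuous function
$$G=\log\kappa+\ell^{-2}\big(8a^2-|x|^2\big).$$
We have $G(x^*)\ge G(0)=0$. On $C\cap\partial B$ we have $G\le\log2+0.08-1<0$. So $x^*\in B$. Also $\log\kappa(x^*)\ge-0.08$, whence $\kappa(x^*)^2>1/2$.

The integral curves of $E_1$ and $E_2$ through $x^*$ stay in $C$ for a short time. So $\mathcal LG(x^*)\le0$. But Lemma 4.3 gives, at $x^*$,
$$\mathcal LG\ \ge\ \frac1{\kappa^2}\Big(|b|^2-\frac{4|b|}{\ell}-\frac4{\ell^2}\Big)+\frac{16}{\ell^2}\ \ge\ \frac{16-8\kappa^{-2}}{\ell^2}\ >\ 0 .$$
This contradiction proves the first assertion. For the second, choose $x_0$ with $\lambda(x_0)>0$ and let $R\to\infty$. ∎

**Corollary 4.5.** (i) *(Picard theorem.) A non-constant semiconformal map $\mathbb R^m\to S^n$ omits at most one point.*

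(ii) *(Harnack inequality.) If $f$ is semiconformal and nowhere zero on $B(0,2R)$, then $\sup|f|\le C(m)\inf|f|$ on $B(0,R)$.*

*Proof.* For (i), project stereographically from an omitted point. For (ii), the theorem gives $\big|\nabla\log|f|\big|\le1/(c(m)R)$ on $B(0,R)$. ∎

## 5. Bernstein theorems

Let $f$ be defined outside a compact subset of $\mathbb R^m$. We say that $f$ has a *pole at infinity* if, for some real $d>0$, the map
$$F(x,\varepsilon)=\varepsilon^df(x/\varepsilon)\qquad(\varepsilon>0)$$
extends real-analytically to a neighbourhood of $(\mathbb R^m\setminus\{0\})\times\{0\}$, with $F(\cdot,0)\not\equiv0$. This holds, for instance, for any non-zero real-analytic map on $\mathbb R^m\setminus\{0\}$ which is positively homogeneous of degree $d$.

**Theorem 5.1.** *A semiconformal map to $\mathbb R^n$, $n\ge3$, with a pole at infinity agrees near infinity with a polynomial harmonic morphism. If it is defined on all of $\mathbb R^m$, the two agree everywhere.*

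*Proof.* Write $F=\sum_{j\ge0}\varepsilon^jF_j$. Each $F_j$ is analytic and homogeneous of degree $d-j$, and $F_0$ is semiconformal. After a similarity of the codomain, $|F_0(x)|\le|x|^d$ and $F_0(p)=e_1$ for some unit vector $p$.

Let $X$ and $H$ be the gradient and Hessian at $p$ of $u=F_0^1+iF_0^2$. The function $\operatorname{Re}u-|x|^d$ has a maximum at $p$. Hence $X=d(p+iq)$ for a unit vector $q\perp p$, and
$$\operatorname{Re}H\le d\,I\quad\text{on }p^\perp .\tag{5.1}$$

We have $HX=0$ and, by homogeneity, $Hp=(d-1)X$. So $H$ preserves the complex plane spanned by $p,q$, and is nilpotent on it. It also preserves the orthogonal complement. The Hermitian part of the symmetric matrix $H$ is $\operatorname{Re}H$. So (5.1) shows that every eigenvalue $\mu$ of $H$ satisfies $\operatorname{Re}\mu\le d$.

Write the points of the plane as $\frac12z(p-iq)+\frac12\tilde z(p+iq)$. The real points are those with $\tilde z=\bar z$. The null line $p+tX$ is given by $z=1$, $\tilde z=\zeta$, where $\zeta=1+2dt$. The zeros of $\det(I+tH)$ are at $\zeta=1-2d/\mu$. Since $\operatorname{Re}\mu\le d$, *none of them lies in the disc $|\zeta|<1$.*

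Let $g$ be a component of $\partial^\alpha F_j$. It is homogeneous of degree $l=d-j-|\alpha|$. Apply Lemma 1.1 to $F(\cdot,\varepsilon)$, and differentiate in $x$ and $\varepsilon$. This shows that $\phi(\zeta)=g(1,\zeta)$ is rational, with poles only at zeros of $\det(I+tH)$. So $\phi$ has no poles in $|\zeta|<1$.

Near $(1,1)$, homogeneity gives $g(z,\tilde z)=z^l\phi(\tilde z/z)$. As $g$ is real,
$$\phi(\zeta)=\zeta^l\,\overline{\phi(1/\bar\zeta)} .$$
Suppose that $\phi\ne0$. Then $l$ is an integer, $\phi$ has no poles in $1<|\zeta|<\infty$, and $\phi=O(|\zeta|^l)$ at infinity. The identity $g(e^{i\theta},e^{-i\theta})=e^{il\theta}\phi(e^{-2i\theta})$ continues analytically round the real circle, which excludes poles on $|\zeta|=1$. So $\phi$ is a non-zero polynomial, and $l\ge0$.

Thus $\partial^\alpha F_j(p)=0$ whenever $|\alpha|>d-j$. By analyticity, each $F_j$ is a polynomial, and $F_j=0$ for $j>d$. So $f$ equals a non-constant semiconformal polynomial $P$ near infinity. This is harmonic by Ababou, Baird and Brossard (1999).

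Now let $f$ be defined on $\mathbb R^m$. The orbit of a point $x$ with $\lambda(x)>0$ is unbounded. Otherwise $\log\lambda+(f^1)^2$ would have a maximum on its closure, contradicting Lemma 4.3 for $w=f^1+if^2$. So $jf(x)$ is equivalent to a jet of $P$, by Theorem 2.3.

By (1.3), chains send jets of $P$ to jets of $P$. Hence $jf=jP$ on the closure of $\{\lambda>0\}$. At a boundary point of that closure, $dP$ would vanish to infinite order. So the closure is $\mathbb R^m$. ∎

In low dimensions no condition at infinity is needed.

**Theorem 5.2.** *If $m\le2n-3$, every semiconformal map $f:\mathbb R^m\to\mathbb R^n$ is affine.*

*Proof.* Work on the set where $\lambda>0$. Let $A(c,c')$ be the vertical part of $[X_c,X_{c'}]$. Let $\nu\ne0$ be any null vector, and let $e,e'\in\nu^\perp$. By (1.1),
$$(I+tH_\nu)^{-2}X_e\cdot X_{e'}=(\lambda^2\circ\Phi_t)\,e\cdot e' .$$
The coefficients of $t$ and $t^2$ show that $H_\nu X_e\cdot X_{e'}$ and $H_\nu X_e\cdot H_\nu X_{e'}$ are multiples of $e\cdot e'$. Since $[X_\nu,X_e]=-2H_\nu X_e$, it follows that
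$$A(\nu,e)\cdot A(\nu,e')=\sigma\,e\cdot e'$$
for a scalar $\sigma$. The space $\nu^\perp/\nu$ is non-degenerate, of dimension $n-2>m-n$. So $\sigma=0$.

Take $\nu=a+ib$ and $e=e'=c$, with $a,b,c$ real and orthonormal. We find that $a\mapsto A(a,c)$ is conformal or zero on $c^\perp$. Comparing dimensions again gives $A=0$.

The horizontal distribution is therefore integrable. By (0.1), the vertical part of $\nabla_{X_a}X_b$ is that of $\frac12\delta_{ab}\nabla\lambda^2$. So each horizontal leaf is umbilic, and is open in a round $n$-sphere or an $n$-plane. By Liouville's theorem, $f$ is a Möbius map on it.

The dilation of a Möbius map does not tend to zero at a finite point, so the leaf is the whole sphere or plane. As $f$ has no poles, the leaf is a plane and $f$ is a similarity on it. Both the horizontal and vertical parts of $\nabla\lambda$ therefore vanish, and $\lambda$ is constant.

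Finally, the integral curves of $X_a$ are now complete lines. Along them the real symmetric matrix $H=\operatorname{Hess}f^a$ satisfies $H'=-H^2$. This forces $H=0$. ∎

## 6. Examples

**Example 6.1.** The Hopf polynomials $(p,q)\mapsto(|p|^2-|q|^2,\,2p\bar q)$, over the complex numbers, quaternions and octonions, map $\mathbb R^{2n-2}$ to $\mathbb R^n$ for $n=3,5,9$. So the bound in Theorem 5.2 is sharp for these $n$.

In stereographic coordinates, the Hopf fibration $S^7\to S^4$ is a bracket-generating semiconformal map which is neither polynomial nor harmonic. So 'algebraic' cannot be replaced by 'polynomial' in Theorem 3.3.

**Example 6.2.** Let $c(s)$ be a smooth regular curve in $\mathbb R^{n+1}$, with an orthonormal frame $(N_a)$ parallel in its normal bundle. Near the curve, put
$$f\Big(c(s)+\sum y_aN_a(s)\Big)=y .$$
This is a Riemannian submersion, whose orbits are pieces of the normal hyperplanes. It is affine on each orbit, but in general it is not analytic. So the hypothesis on brackets is needed in Theorems 3.3 and 3.4.

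**Example 6.3.** For $n=2$, the map $\exp(x_1+ix_2)$ violates the conclusions of Theorems 2.3 and 4.4.

Moreover, when $n=2$, a globally defined algebraic semiconformal map need not be polynomial. On $\mathbb R^3$, put $z=x_1+ix_2$, $\rho=|z|^2$ and $\xi=x_3+i$. Since $\xi^2-3\rho\notin[0,\infty)$, it has an analytic square root $S$ with $\operatorname{Im}S>0$. Put
$$f=z\,\frac{(S+2\xi)^2}{S+\xi}.$$
For $g=\log(f/z)$, equation (0.1) reads $4g_\rho(1+\rho g_\rho)+g_\xi^2=0$. This holds because
$$g_\xi=\frac3{S+2\xi},\qquad g_\rho=\frac{-3}{2(S+2\xi)(S+\xi)},\qquad1+\rho g_\rho=\frac{3(S+\xi)}{2(S+2\xi)} .$$

## 7. Notes and comments

*Section 1.* The use of null lines comes from Baird and Wood (2003b), where $n=2$. What is added here is the second formula of (1.1). It requires a non-null direction orthogonal to $\nu$, and so $n\ge3$. Rationality along real horizontal geodesics was used for Riemannian foliations of spheres by Gromoll and Grove (1988).

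*Sections 2–3.* The chains are modelled on the Segre sets of CR geometry (Baouendi, Ebenfelt and Rothschild 1996). Going out along a chain and returning is a familiar device in the theory of orbits (Sussmann 1973). The Baire argument in Lemma 3.2 follows Boas (1935).

For $n=2$, the analytic solutions depend on arbitrary functions (Nurowski 2006), and there are non-analytic conformal foliations (Baird and Eastwood 2013). For $n\ge3$, the closest earlier local results known to us concern harmonic morphisms with one-dimensional fibres (Bryant 2000, Pantilie 2006).

*Section 4.* Semiconformal maps are also called *conformal in the sense of Gromov*. Gromov asked which parts of classical function theory extend to them; see Zorich (2021), who discusses bounded maps. The rescaling in Theorem 4.4 is that of Brody (1978). Lemma 4.3 is a form of the curvature equation for horizontally conformal submersions (Baird and Wood 2003a, Chapter 11).

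*Section 5.* For harmonic morphisms on $\mathbb R^m$, Theorems 5.1 and 5.2 follow from the theorem of Ababou, Baird and Brossard (1999), which includes the degree bound $(m-2)/(n-2)$. We expect every semiconformal map $\mathbb R^m\to\mathbb R^n$ with $n\ge3$ to be polynomial, but have not proved this. Example 6.3 shows that algebraicity alone would not give it when $n=2$.

*Section 6.* The normal-plane construction of Example 6.2 appears for $n=2$ in Baird and Wood (2003b). Non-harmonic semiconformal functions on all of $\mathbb R^3$ were found earlier by Baird and Ghandour (2017).
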